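\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent{\em Proof. }}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Khintchine's theorem, Hausdorff measures and algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Khintchine--Jarn\'{\i}k theorem is established for approximation in $\R^n$ by algebraic points of degree $d$, valid for all $d\le\exp(c\sqrt n)$. In this range almost every point has approximation exponent $1+1/n$, exactly as for rational points. This solves the $n$--dimensional form of Wirsing's problem for these degrees. When $d>n$ there are too many algebraic points for a direct Borel--Cantelli argument. We show that the excess lies on a small family of varieties of low dimension. When $d$ is polynomial in $n$, we also locate the Hausdorff dimension at which the law breaks down.
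\end{abstract}

\section{Introduction}

Let $n$ and $d$ be positive integers, let $\I^n:=[0,1]^n$ and let $|\cdot|$ denote the supremum norm. A point $\ba=(\alpha_1,\dots,\alpha_n)\in\C^n$ is {\em algebraic} if $K:=\Q(\ba)$ is a number field. Its {\em degree} is $[K:\Q]$ and its {\em height} is
$$
H(\ba)\ :=\ \frac1{\Nm\fa_{\ba}}\prod_{\sigma:K\to\C}\max(1,|\sigma\ba|)\ ,
$$
where $\fa_{\ba}$ is the fractional ideal of $K$ generated by $1,\alpha_1,\dots,\alpha_n$. This is the Weil height relative to $K$. For $n=1$ it is the Mahler measure, and for a rational point $\mathbf p/q$ in lowest terms it is $\max(|q|,|\mathbf p|)$.

Throughout, $\psi:[1,\infty)\to(0,\infty)$ is a non-increasing function tending to zero. Let $W_d(\psi)$ be the set of $\x\in\I^n$ for which
$$
|\x-\ba|\ <\ \psi(H(\ba))
$$
has infinitely many algebraic solutions $\ba\in\C^n$ of degree at most $d$. Let $W_d^*(\psi)\subset W_d(\psi)$ be the set obtained by allowing only real points $\ba$ of degree exactly $d$. When $\psi(h)=h^{-\tau}$ we write $W_d(\tau)$ and $W_d^*(\tau)$, and we put
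$$
\omega_d(\x)\ :=\ \sup\{\tau:\x\in W_d(\tau)\}\ .
$$
The problem is to find the size of these $\limsup$ sets, and first of all the almost sure value of $\omega_d$.

\subsection{The Lebesgue measure theory}

The following cases are classical, or follow from known counting results.

\begin{description}
\item[\quad $d=1$ :] By Khintchine's theorem \cite{Kh}, the measure of $W_1(\psi)$ is zero or one according as $\sum h^n\psi(h)^n$ converges or diverges. The almost sure exponent is $1+1/n$.
\item[\quad $n=1$ :] Sprind\v{z}uk's solution \cite{Spr} of Mahler's problem gives the almost sure exponent $d+1$. Beresnevich \cite{Ber} proved the zero--one law, which is governed by $\sum h^d\psi(h)$.
\item[\quad $n>d$ :] By the work of Schmidt \cite{SchN} and Gao \cite{Gao} there are $O(X^{n+1})$ points of degree $d$ and height at most $X$; see also \cite{Gui,Wid}. So the convergence part of Khintchine's theorem carries over by the Borel--Cantelli lemma.
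\end{description}

In each case the answer can be read off from the number of approximating points. For $d>n\ge2$ this is no longer so. A single coordinate axis carries at least a constant times $X^{d+1}$ points of degree $d$ and height at most $X$, yet these are of no use for approximating a typical $\x$. For fixed $n$ and large $d$, Philippon's approximation conjecture \cite{Phi} predicts an exponent of order at least $d^{1/n}$, with an unspecified constant. As far as we know, the almost sure exponent has not been determined for any pair with $d>n\ge2$.

We determine it, and prove the full zero--one law, whenever
\begin{equation}\label{range}
d\ge2\qquad\text{and}\qquad n\ \ge\ 30000\,(\log d)^2\ .
\end{equation}
Logarithms are natural, and $|\ \ |_n$ denotes Lebesgue measure on $\R^n$.

\begin{theorem}\label{t1}
Assume \eqref{range}. Then
$$
|W_d(\psi)|_n=|W_d^*(\psi)|_n=
\begin{cases}
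0&\text{if }\ \sum_{h=1}^\infty h^n\psi(h)^n<\infty\,,\\[1ex]
1&\text{if }\ \sum_{h=1}^\infty h^n\psi(h)^n=\infty\,.
\end{cases}
$$
\end{theorem}

The criterion does not involve $d$. On the line each extra degree adds one to the exponent, whereas in $\R^n$ nothing is gained from any degree up to $\exp(c\sqrt n)$.

Wirsing's problem \cite{Wir} asks for the best exponent that is valid at {\em every} transcendental real number; see \cite{Bug,Poe} for its history. The same question can be asked in $\R^n$. Dirichlet's theorem gives $\omega_d(\x)\ge1+1/n$ for all $\x\notin\Q^n$, and so Theorem~\ref{t1} answers it in the range \eqref{range}.

\begin{corollary}\label{c1}
Assume \eqref{range}. The minimum of $\omega_d(\x)$ over all non-algebraic $\x\in\I^n$ is $1+1/n$, and it is attained almost everywhere.
\end{corollary}

\subsection{The general metric theory}

Write $\cH^f$ for the Hausdorff measure associated with a dimension function $f$; the definitions are in \S\ref{HM}. The Hausdorff theory for $d=1$ is due to Jarn\'{\i}k \cite{Jar}. For $n=1$ it begins with the dimension formula of Baker and Schmidt \cite{BS}, and the measure statements can be found in \cite{BDV,Bug}. Our main result is the following. It contains Theorem~\ref{t1} as the case $f(\rho)=\rho^n$.

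\begin{theorem}\label{t2}
Assume \eqref{range} and let $s:=5\log d$. Let $f$ be a dimension function such that $\rho^{-n}f(\rho)$ is monotonic and $f(\rho)=O(\rho^s)$ as $\rho\to0$. Then
$$
\cH^f(W_d(\psi))=\cH^f(W_d^*(\psi))=
\begin{cases}
0&\text{if }\ \sum_{h=1}^\infty h^nf(\psi(h))<\infty\,,\\[1ex]
\cH^f(\I^n)&\text{if }\ \sum_{h=1}^\infty h^nf(\psi(h))=\infty\,.
\end{cases}
$$
\end{theorem}

Taking $f$ and $\psi$ to be powers gives a higher dimensional Baker--Schmidt theorem.

\begin{corollary}\label{c2}
Assume \eqref{range} and let $1+1/n\le\tau\le(n+1)/(5\log d)$. Then
$$
\dim W_d(\tau)\ =\ \dim W_d^*(\tau)\ =\ \dim\{\x\in\I^n:\omega_d(\x)=\tau\}\ =\ \frac{n+1}{\tau}\ .
$$
\end{corollary}

Some condition on $f$ is necessary. When $d$ is polynomial in $n$ we can say what it is.

\begin{theorem}\label{t3}
\begin{itemize}
\item[{\rm(a)}] For every integer $j\ge0$ and every $\ve>0$ there is $c=c(j,\ve)>0$ with the following property. Theorem~\ref{t2} holds with $s:=j+\ve$, and with \eqref{range} replaced by $2\le d\le c\,n^{j+1}$.
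\item[{\rm(b)}] Let $1\le j\le n$ and $d\ge((n+2)\,j!)^j$. Then for $\psi(h)=h^{-(n+2)/j}$ we have $\cH^j(W_d(\psi))>0$, although $\sum h^n\psi(h)^j$ converges.
\end{itemize}
\end{theorem}

Thus for $d$ between a large multiple of $n^j$ and a small multiple of $n^{j+1}$, the law holds from dimension $j+\ve$ upwards and fails in dimension $j$. Part (b) with $j=n$ shows that Theorem~\ref{t1} itself needs an upper bound on $d$. Where Jarn\'{\i}k's formula stops, the dimension asymptotically descends through the integers.

\begin{corollary}\label{c3}
Fix $A>0$, $B\ge1$ and $\kappa>0$ with $A/B\notin\Z$. Let $d=\lceil n^A\rceil$ and $\tau=\kappa n^B$. Then
$$
\dim W_d(\tau)\ =\ \max\Big\{\frac{n+1}\tau\,,\ \Big\lfloor\frac AB\Big\rfloor\Big\}+o(1)\qquad\text{as }n\to\infty\ .
$$
\end{corollary}

The divergence part of Theorem~\ref{t2} needs only one number field, and is proved by ubiquity and mass transference. The work lies in the convergence part, which must deal with all fields of degree at most $d$ together. It rests on the following covering theorem. Given $d\ge2$, let $D_i$ be the least integer $D\ge1$ with $\binom{D+i}{i}\ge2d$, and put
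\begin{equation}\label{bj}
r:=\Big\lfloor\frac{\log d}{\log(3/2)}\Big\rfloor\ ,\qquad
b_j:=1200\,r(r+1)+2\sum_{i=j+1}^rD_i\qquad(0\le j\le r)\ .
\end{equation}

\begin{theorem}\label{t4}
Assume \eqref{range}, and let $0\le j\le r$ and $X\ge1$. With $O(X^{n+1})$ exceptions, the algebraic points of $\C^n$ of degree at most $d$ and height at most $X$ lie on $O(X^{b_j})$ irreducible varieties of dimension at most $j$ and degree $O(1)$. The implied constants depend only on $n$ and $d$.
\end{theorem}

The point is that $b_j$ does not depend on $n$. To prove the theorem we project $\ba$ onto at most $r$ of its coordinates, chosen so that all the other coordinates are rational functions of them. Either these functions have few coefficients, which confines $\ba$ to one of a few varieties, or there are few possibilities for the projected point. In the second case there are few possible fields, and we count within each of them.

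\medskip

{\em Remark. \ } Describing a number field by small polynomial relations among a few of its elements is an idea of Couveignes \cite{Cou}, which was developed by Lemke Oliver and Thorne \cite{LOT}. We use the bound of \cite{LOT} for the number of fields, whose exponent also has order $(\log d)^2$. Counting points field by field is the method of \cite{SchN,Gao,Wid}.

\medskip

{\em Remark. \ } Our results concern large dimensions. The constant in \eqref{range} has not been optimised, and as it stands \eqref{range} admits $d>n$ only when $n$ is about $10^7$ or more. We do not determine the almost sure exponent outside this range, for instance for $d>n=2$.

\section{Preliminaries}

Unless stated otherwise, the constants implied by $\ll$, $\gg$ and $O(\cdot)$ depend only on $n$ and $d$. Balls in $\R^n$ are taken in the supremum norm.

\subsection{Hausdorff measures and mass transference}\label{HM}

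By a dimension function we mean a continuous non-decreasing $f:[0,\infty)\to[0,\infty)$ with $f(0)=0$. For $F\subset\R^n$, the measure $\cH^f(F)$ is the limit as $\delta\to0$ of the infimum of $\sum f(\rho_i)$ over countable covers of $F$ by balls of radii $\rho_i\le\delta$. We write $\cH^s$ when $f(\rho)=\rho^s$, and $\dim F:=\inf\{s:\cH^s(F)=0\}$.

We use the Mass Transference Principle of Beresnevich and Velani \cite{BV1}, in the local form given in \cite[Lemma~2]{BV2}.

\begin{lemma}\label{mtp}
Let $B(\x_i,\rho_i)$ be balls in $\R^n$ with $\rho_i\to0$, and let $f$ be a dimension function with $\rho^{-n}f(\rho)$ monotonic. If almost every point of $\I^n$ lies in infinitely many of the balls $B(\x_i,f(\rho_i)^{1/n})$, then
$\cH^f(\I^n\cap\limsup B(\x_i,\rho_i))=\cH^f(\I^n)$.
\end{lemma}

\subsection{Ubiquity}

By Northcott's theorem there are only finitely many points of bounded degree and height. The next statement is a special case of \cite[Corollary~2]{BDV}.

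\begin{lemma}\label{ubi}
Let $\cR\subset\R^n$ be a set of algebraic points of degree $d$ and let $\kappa>0$. Suppose that for every ball $B\subset\I^n$ and all $X\ge X_0(B)$,
\begin{equation}\label{ubiq}
\Big|\,B\cap\bigcup_{\ba\in\cR,\ H(\ba)\le X}B\big(\ba,\kappa X^{-1-1/n}\big)\Big|_n\ \ge\ \tfrac12|B|_n\ .
\end{equation}
If $\varphi>0$ is non-increasing and $\sum h^n\varphi(h)^n=\infty$, then almost every point of $\I^n$ lies in $B(\ba,\varphi(H(\ba)))$ for infinitely many $\ba\in\cR$.
\end{lemma}

\subsection{Real points near a complex variety}

\begin{lemma}\label{tube}
Let $Y\subset\C^n$ be an irreducible variety of dimension $i$ and let $0<\rho\le1$. The set of $\x\in\I^n$ within distance $\rho$ of $Y$ can be covered by $O(\rho^{-i}\deg Y)$ balls of radius $\rho$.
\end{lemma}

\begin{proof}
We may assume that $i\ge1$. It suffices to bound the size $M$ of a $5\rho$--separated subset. For each of its points choose a point of $Y$ within distance $\rho$. The Euclidean balls of radius $\rho$ about the chosen points are disjoint. They lie in $\Omega^n$, where $\Omega:=\{z\in\C:-2\le\Re z\le3,\ |\Im z|\le2\rho\}$.

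We use two standard facts about the $2i$--dimensional volume of $Y$; see \cite{Chi}. By Lelong's inequality, the volume of $Y$ in each of the balls is $\gg\rho^{2i}$. By Wirtinger's formula, the volume of $Y\cap\Omega^n$ is the sum of the volumes of its projections to the coordinate $i$--planes, counted with multiplicity. The multiplicity is at most $\deg Y$ almost everywhere. Hence $M\rho^{2i}\ll(20\rho)^i\deg Y$.
\end{proof}

\section{Proof of Theorems \ref{t2} and \ref{t3}(a)}

\subsection{The case of convergence}\label{conv}

In this section we assume Theorem~\ref{t4}, which is proved in \S\ref{cover}. Constants may also depend on $f$. Suppose that \eqref{range} holds, that $f(\rho)=O(\rho^s)$, and that for some $0\le j\le r$
\begin{equation}\label{theta}
\theta\ :=\ b_j+\frac{j(n+1)}s\ <\ n+1\ .
\end{equation}
We show that $\cH^f(W_d(\psi))=0$ if $\sum h^nf(\psi(h))$ converges. By monotonicity, convergence means that
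\begin{equation}\label{cond}
\sum_{t=0}^\infty2^{t(n+1)}f(\psi(2^t))\ <\ \infty\ .
\end{equation}

Let $F_t$ be the set of $\x\in\I^n$ within distance $\psi(2^t)$ of a point of degree at most $d$ and height at most $2^{t+1}$. By Northcott's theorem, $W_d(\psi)\subset\limsup F_t$. Let $\psi(2^t)\le\rho\le1$. By Theorem~\ref{t4} and Lemma~\ref{tube}, the set $F_t$ is covered by
\begin{equation}\label{cov}
O(2^{t(n+1)})\text{ balls of radius }\psi(2^t)\qquad\text{and}\qquad O(2^{tb_j}\rho^{-j})\text{ balls of radius }\rho\ .
\end{equation}
For large $t$ take $\rho:=\max\{\psi(2^t),2^{-t(n+1)/s}\}$. Then $2^{tb_j}\rho^{-j}\le2^{t\theta}$ and $f(\rho)\ll f(\psi(2^t))+2^{-t(n+1)}$. So the sum of $f$ over the radii of the cover is
$$
\ll\ 2^{t(n+1)}f(\psi(2^t))+2^{-t(n+1-\theta)}\ .
$$
This is summable in $t$ by \eqref{theta} and \eqref{cond}. Hence $\cH^f(W_d(\psi))=0$.

It remains to verify \eqref{theta}. For Theorem~\ref{t2} take $j=r$. Since $r\le2.47\log d$, we have $r/s<1/2$ and $b_r\le2400r^2<n/2$, as required.

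For Theorem~\ref{t3}(a) let $c\le1$. The inequality $2\le cn^{j+1}$ forces $n$ to be large when $c$ is small. Since $\log d\le(j+1)\log n$, it follows that \eqref{range} holds. Next, $D_i\le i(2d)^{1/i}$ because $\binom{D+i}i\ge(1+D/i)^i$. With $j':=\min(j,r)$ this gives
\begin{equation}\label{bsize}
b_{j'}\ \le\ 2(j+1)(2d)^{1/(j+1)}+2r^2(2d)^{1/(j+2)}+2400r^2\ .
\end{equation}
The first term is at most $2(j+1)(2c)^{1/(j+1)}n$, and for fixed $j$ the others are $o(n)$ as $n\to\infty$. So $b_{j'}<\ve(n+1)/(j+\ve)$ if $c$ is small enough in terms of $j$ and $\ve$. This gives \eqref{theta} for $j'$ and $s=j+\ve$. \hfill$\Box$

\subsection{The case of divergence}

This part holds for all $n\ge2$ and all $d$. Fix a field $K\subset\R$ of degree $d$, for example $\Q(2^{1/d})$, and let $\cR:=\{\ba\in K^n:\Q(\ba)=K\}$. Constants may now depend on $K$. We verify \eqref{ubiq} by the usual argument, starting from Dirichlet's theorem over $K$ (compare \cite{SchK}).

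Let $\Lambda$ be the set of $u\in\cO_K$ with $|\sigma u|\le1$ for every embedding $\sigma$ other than the inclusion. The norm of a non-zero algebraic integer has modulus at least one. So non-zero elements of $\Lambda$ have $|u|\ge1$, and distinct elements differ by at least $2^{1-d}$. In particular, an interval of length $T$ contains $O(T+1)$ elements of $\Lambda$.

Apply Minkowski's theorem to the lattice $\cO_K^{n+1}$. It gives a constant $c_1$ such that for every $\x\in\I^n$ and $Q\ge1$ there is a non-zero $(q,\mathbf p)\in\Lambda^{n+1}$ with
$$
|q|\le Q\ ,\qquad|q\x-\mathbf p|\le c_1Q^{-1/n}\ .
$$
Take $Q>c_1^n$. Then $q\ne0$, since $q=0$ would force $\mathbf p=\mathbf0$. Also $|\mathbf p|\le2Q$, so the height of $\ba:=\mathbf p/q$ relative to $K$ satisfies
$$
H(\ba)^{[K:\Q(\ba)]}\ \le\ \prod_\sigma\max(|\sigma q|,|\sigma\mathbf p|)\ \le\ 2Q\ .
$$

Let $B\subset\I^n$ be a ball of diameter $\ell$ and let $0<\delta<1$. The set of $\x\in B$ having a solution with $|q|\le\delta Q$ has measure
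$$
\ll\sum_{q\in\Lambda,\ 1\le|q|\le\delta Q}(|q|\ell+1)^n\,\frac1{Q|q|^n}\ \ll\ \delta|B|_n+Q^{-1}\ .
$$
Fix $\delta$, independently of $B$, so that this measure is at most $|B|_n/4$ for large $Q$. Every other $\x\in B$ lies within $c_1\delta^{-1}Q^{-1-1/n}$ of its point $\ba$.

If $\ba\notin\cR$, then $\ba$ generates one of the finitely many proper subfields of $K$, and $H(\ba)\le(2Q)^{1/2}$. By Schanuel's theorem \cite{Scha} there are $O(Q^{(n+1)/2})$ such points. The corresponding $\x$ form a set of measure $O(Q^{-(n+1)/2})$. This proves \eqref{ubiq} with $X=2Q$.

Now suppose that $\sum h^nf(\psi(h))$ diverges. By Lemma~\ref{ubi}, almost every point of $\I^n$ lies in infinitely many of the balls $B(\ba,f(\psi(H(\ba)))^{1/n})$ with $\ba\in\cR$. Lemma~\ref{mtp} gives $\cH^f(W_d^*(\psi))=\cH^f(\I^n)$. Since $W^*_d(\psi)\subset W_d(\psi)$, this completes the proof of Theorems~\ref{t2} and~\ref{t3}(a). \hfill$\Box$

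\section{A covering theorem for algebraic points}\label{cover}

\subsection{Boxes in a number field}

Let $K\subset\C$ be a number field of degree $d$, and let $\Delta$ be the modulus of its discriminant. A {\em box} in $K$ is a pair $L=(\fa,w)$, where $\fa$ is a non-zero fractional ideal and $w=(w_\sigma)$ is a family of positive numbers, indexed by the embeddings $\sigma:K\to\C$, with $w_{\bar\sigma}=w_\sigma$. In other words, it is an Arakelov divisor. Put
$$
v(L):=\frac1{\Nm\fa}\prod_\sigma w_\sigma\ ,\qquad
\|\xi\|_L:=\max_\sigma\frac{|\sigma\xi|}{w_\sigma}\ ,\qquad
\Gamma(L):=\{\xi\in\fa:\|\xi\|_L\le1\}\ .
$$
We call $v(L)$ the {\em volume} of $L$. The function $\|\cdot\|_L$ extends to a norm on $K\otimes\R$. The box $L^D:=(\fa^D,(w_\sigma^D))$ has volume $v(L)^D$, and any product of $D$ elements of $\Gamma(L)$ lies in $\Gamma(L^D)$. Since $\prod_\sigma|\sigma\xi|\ge\Nm\fa$ for non-zero $\xi\in\fa$, we have
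\begin{equation}\label{liou}
\|\xi\|_L\ \ge\ v(L)^{-1/d}\qquad(\xi\in\fa,\ \xi\ne0)\ .
\end{equation}

\begin{lemma}\label{siegel}
Let $L=(\fa,w)$ have volume at most $V$, where $V\ge1$, and let $e>0$.
\begin{itemize}
\item[{\rm(i)}] If $T\ge1$, then a $\Q$--subspace of $K$ of dimension at most $e$ contains at most $(3TV^{1/d})^e$ elements $\xi\in\fa$ with $\|\xi\|_L\le T$.
\item[{\rm(ii)}] If $\xi_1,\dots,\xi_N\in\Gamma(L^D)$ span a $\Q$--space of dimension at most $e<N$, then $\sum c_l\xi_l=0$ for some integers $c_l$, not all zero, with $|c_l|\le(3NV^{D/d})^{e/(N-e)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{liou}, the open balls of radius $\frac12V^{-1/d}$ about the elements in (i) are disjoint. Comparing volumes in the real span of the subspace gives (i).

Part (ii) is a form of Siegel's lemma. Let $M\ge1$ be the integer part of the stated bound. By (i), the sums $\sum c_l\xi_l$ with $0\le c_l\le M$ take at most $(3NMV^{D/d})^e<(M+1)^N$ values. So two of them coincide.
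\end{proof}

Call a box {\em standard} if $\fa\supset\cO_K$ and every $w_\sigma$ lies in $\{1,2,4,\dots\}$. The sum of $v(L)^{-2}$ over all standard boxes in $K$ is at most $(4/3)^d\zeta_K(2)\le(4\zeta(2)/3)^d$. Therefore, uniformly in $K$,
\begin{equation}\label{std}
\#\{L\text{ standard}:v(L)\le V\}\ \ll\ V^2\ .
\end{equation}
Given a point $\ba$ with $\Q(\ba)=K$, let $L_{\ba}$ be the standard box with ideal $\fa_{\ba}$ whose weights are the numbers $\max(1,|\sigma\ba|)$ rounded up to powers of two. Then
\begin{equation}\label{La}
1,\alpha_1,\dots,\alpha_n\in\Gamma(L_{\ba})\qquad\text{and}\qquad v(L_{\ba})\le2^dH(\ba)\ .
\end{equation}
In particular, every monomial of degree at most $D$ in $\ba$ lies in $\Gamma(L_{\ba}^D)$.

\subsection{Rich points}

A point $\ba\in\C^n$ of degree $d$ will be called {\em rich} if $\Gamma(L_{\ba})$ spans a $\Q$--space of dimension greater than $d/2$. To count rich points we need the bound
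\begin{equation}\label{fields}
\#\{K\subset\C:[K:\Q]=d,\ \Delta\le Z\}\ \ll\ Z^{3(\log d)^2}\qquad(d\ge2)\ .
\end{equation}
For $d\ge6$ this is \cite[Theorem~1.1]{LOT}, where the constant is $1.564$ rather than $3$. For $d\le5$ it follows from Schmidt's bound $Z^{(d+2)/4}$ in \cite{SchF}.

\begin{lemma}\label{rich}
Assume \eqref{range}. There are $O(X^{n+1})$ rich points of degree $d$ and height at most $X$.
\end{lemma}

\begin{proof}
Let $\ba$ be such a point. Put $K:=\Q(\ba)$, $L:=L_{\ba}=(\fa,w)$ and $V:=v(L)\le2^dX$. Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of $\|\cdot\|_L$ on $\fa$, and let $k:=\lfloor d/2\rfloor+1$. Since $\ba$ is rich, $\lambda_k\le1$.

We first bound $\lambda_k$ from below by multiplying short vectors, as is done for rings of integers in \cite{BSTTTZ}. Choose linearly independent $\xi_1,\dots,\xi_k\in\fa$ with $\|\xi_i\|_L\le\lambda_k$. The products $\xi_i\xi_l$ span $K$. Otherwise there would be $\eta\ne0$ in $K$ with $\mathrm{Tr}(\eta\xi_i\xi_l)=0$ for all $i,l$, and the non-degenerate form $\mathrm{Tr}(\eta xy)$ would have a totally isotropic subspace of dimension greater than $d/2$. So we can pick $d$ linearly independent products $\gamma_1,\dots,\gamma_d\in\fa^2$, and
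$$
(\Nm\fa)^2\sqrt\Delta\ \le\ |\det(\sigma\gamma_i)|\ \le\ d!\,\lambda_k^{2d}\prod_\sigma w_\sigma^2\ .
$$
Thus $\lambda_k^d\gg\Delta^{1/4}/V$. Also $\lambda_1^d\ge1/V$ by \eqref{liou}, and $d-k+1\ge d/2$. The standard bound for lattice points in terms of successive minima (see \cite{Henk}) now gives, for $T\ge1$,
\begin{equation}\label{saving}
\#\{\xi\in\fa:\|\xi\|_L\le T\}\ \ll\ \prod_{i=1}^d\max\Big(1,\frac T{\lambda_i}\Big)\ \le\ \frac{T^d}{\lambda_1^{k-1}\lambda_k^{d-k+1}}\ \ll\ T^dV\Delta^{-1/8}\ .
\end{equation}

Next we replace $L$ by a box from a list that does not depend on $X$. Put $\lambda:=(\sqrt\Delta/V)^{1/d}$. By Minkowski's theorem there is a non-zero $\gamma\in\fa$ with $\|\gamma\|_L\le\lambda$. The box with ideal $\fa_0:=\gamma^{-1}\fa\supset\cO_K$ and weights $\lambda w_\sigma/|\sigma\gamma|\ge1$ has volume $\sqrt\Delta$. Rounding these weights up to powers of two gives a standard box $L_0$ with $v(L_0)\le2^d\sqrt\Delta$ and
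\begin{equation}\label{compare}
\|\xi/\gamma\|_{L_0}\ \le\ \lambda^{-1}\|\xi\|_L\ \le\ 2\,\|\xi/\gamma\|_{L_0}\qquad(\xi\in K)\ .
\end{equation}
Consider the set
$$
E(L_0):=\big\{\eta\in\fa_0:\|\eta\|_{L_0}\le2(X/\sqrt\Delta)^{1/d}\big\}\ ,
$$
which depends only on $L_0$ and $X$. By \eqref{La} and the first inequality in \eqref{compare}, it contains $1/\gamma,\alpha_1/\gamma,\dots,\alpha_n/\gamma$. These $n+1$ elements determine $\ba$. By the second inequality in \eqref{compare}, and \eqref{saving} with $T=4(X/V)^{1/d}\ge2$, we have $\#E(L_0)\ll X\Delta^{-1/8}$.

By \eqref{std}, only $O(\Delta)$ boxes $L_0$ arise from a given field $K$. So the number of rich points of height at most $X$ which generate $K$ is $O(X^{n+1}\Delta^{1-(n+1)/8})$. By \eqref{range} we have $(n+1)/8>1+3(\log d)^2$, and hence the sum over $K$ converges by \eqref{fields}.
\end{proof}

\subsection{The cutting lemma}

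By a {\em $\Q$--variety} $Y\subset\C^k$ we mean the zero set of a prime ideal of $\Q[z_1,\dots,z_k]$. Write $\Q[Y]$ for the quotient ring, and $\chi_Y(D)$ for the dimension of the image in $\Q[Y]$ of the polynomials of degree at most $D$. The following growth estimates are proved in the appendix.

\begin{lemma}\label{growth}
Let $Y$ be a $\Q$--variety of dimension $i\ge1$. For all integers $D,t\ge1$,
$$
\chi_Y(D)\ \ge\ \binom{D+i}i\qquad\text{and}\qquad\chi_Y(4tD)\ \ge\ \frac{t(i+1)^2}8\,\chi_Y(D)\ .
$$
\end{lemma}

\begin{lemma}[Cutting lemma]\label{cut}
Let $0\le j\le k$ and let $E_{j+1},\dots,E_k$ be positive integers. Let $\mathcal B\subset\C^k$ be a set of points of degree $d$ and height at most $X$. Suppose that $\chi_Y(E_i)\ge2d$ for every $\Q$--variety $Y$ of dimension $i>j$ which meets $\mathcal B$. Then $\mathcal B$ is covered by
$$
O\big(X^{2(E_{j+1}+\dots+E_k)}\big)
$$
$\Q$--varieties of dimension $j$ and degree $O(1)$. The constants depend only on $k$, $d$ and the $E_i$.
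\end{lemma}

\begin{proof}
We start from $\C^k$ and lower the dimension one step at a time. Let $Y$ be a $\Q$--variety of dimension $i>j$ and degree $O(1)$ which meets $\mathcal B$. Fix $2d$ monomials of degree at most $E_i$ that are linearly independent in $\Q[Y]$.

Let $\bb\in\mathcal B\cap Y$. The values of the monomials at $\bb$ lie in $\Gamma(L_{\bb}^{E_i})$. By Lemma~\ref{siegel}(ii) with $N=2d$ and $e=d$, some non-trivial integer combination $P$ of the monomials vanishes at $\bb$ and has coefficients $O(X^{E_i/d})$. There are $O(X^{2E_i})$ such polynomials $P$, and none of them vanishes identically on $Y$. By the theorems of Krull and B\'ezout, each set $Y\cap\{P=0\}$ is a union of $O(1)$ $\Q$--varieties of dimension $i-1$ and degree $O(1)$. Applying this for $i=k,\dots,j+1$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}

There are $O(X^{n+1})$ rational points of height at most $X$. Lowering $d$ to any value $\ge2$ preserves \eqref{range} and does not increase $r$ or the $D_i$. So, on replacing $j$ by $\min(j,r)$ where necessary, it suffices to treat points $\ba$ of degree exactly $d$ and height at most $X$. Write $K:=\Q(\ba)$.

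\medskip

\noindent{\em Choosing the coordinates. \ } Start with $S_0:=\Q$. Suppose that the $\Q$--subspace $S_l\subset K$ has been defined. If some coordinate $\alpha_i$ satisfies
$$
\dim(S_l+\alpha_iS_l)\ \ge\ \tfrac32\dim S_l\ ,
$$
put $\beta_{l+1}:=\alpha_i$ and $S_{l+1}:=S_l+\alpha_iS_l$. Otherwise stop. A coordinate may be chosen more than once. Since $\dim K=d\ge2$, the process stops after $k$ steps, where $1\le k\le r$.

Let $\bb:=(\beta_1,\dots,\beta_k)$ and $e:=\dim S_k$. The space $S_k$ is spanned by the values at $\bb$ of the square-free monomials in $k$ variables. Choose such monomials $M_1,\dots,M_e$ whose values form a basis.

Fix $1\le i\le n$. The $2e$ numbers $M_l(\bb)$ and $\alpha_iM_l(\bb)$ lie in $\Gamma(L_{\ba}^{r+1})$. As the process has stopped, they span a space of dimension less than $3e/2$. By Lemma~\ref{siegel}(ii) there are integer combinations $P_i$ and $Q_i$ of $M_1,\dots,M_e$, not both zero and with coefficients $O(X^{3(r+1)/d})$, such that
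$$
P_i(\bb)\ =\ \alpha_i\,Q_i(\bb)\ .
$$
If $Q_i(\bb)$ were zero, then so would be $P_i(\bb)$, and the linear independence of the $M_l(\bb)$ would give $P_i=Q_i=0$. Hence
$$
\ba=\Phi(\bb)\ ,\qquad\text{where}\quad\Phi:=(P_1/Q_1,\dots,P_n/Q_n)\ .
$$
It follows that $\Q(\bb)=K$. So $\bb$ has degree $d$, and $H(\bb)\le H(\ba)\le X$.

There are $O(1)$ possibilities for $k$, $e$ and the monomials $M_l$, so we may regard them as fixed. The map $\Phi$ is given by $2en$ coefficients, and therefore
\begin{equation}\label{maps}
\text{the number of possible maps }\Phi\text{ is }O\big(X^{6n(r+1)e/d}\big)\ .
\end{equation}
Put $m:=n/(200r)$. There are two cases.

\medskip

\noindent{\em The case $e\le d/m$. \ } By \eqref{maps} there are $O(X^{1200r(r+1)})$ maps $\Phi$. By the first inequality of Lemma~\ref{growth}, the cutting lemma applies with $E_i=D_i$. So $\bb$ lies on one of $O(X^{2(D_{j+1}+\dots+D_r)})$ $\Q$--varieties $Y$ of dimension $\min(j,k)$ and degree $O(1)$. Then $\ba$ lies in the Zariski closure of
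$$
\Phi\big(Y\smallsetminus\{Q_1\cdots Q_n=0\}\big)\ .
$$
This closure has dimension at most $j$. Since the $P_i$ and $Q_i$ have degree at most $r$, B\'ezout's inequality applied to the graph of $\Phi$ over $Y$ shows that the closure has $O(1)$ components, each of degree $O(1)$. In view of \eqref{bj}, the points in this case lie on $O(X^{b_j})$ varieties of the required kind.

\medskip

\noindent{\em The case $e>d/m$. \ } We show that there are $O(X^{n+1})$ points in this case. By Lemma~\ref{rich} we may assume that $\ba$ is not rich.

Let $Y$ be a $\Q$--variety of dimension $i\ge1$ through $\bb$. The monomials $M_l$ are linearly independent in $\Q[Y]$, because their values at $\bb$ are. So $\chi_Y(k)\ge e>d/m$. Put
$$
E_i:=4k\Big\lceil\frac{16m}{(i+1)^2}\Big\rceil\ .
$$
The second inequality of Lemma~\ref{growth} gives $\chi_Y(E_i)\ge2m\chi_Y(k)>2d$. Since $16\sum_{i\ge1}(i+1)^{-2}<11$, we also have
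$$
2\sum_{i=1}^kE_i\ \le\ 8r(r+11m)\ =\ 8r^2+0.44\,n\ .
$$
By the cutting lemma with $j=0$, there are $O(X^{8r^2+0.44n})$ possibilities for $\bb$, and hence for the field $K=\Q(\bb)$.

Given $K$, there are $O(X^2)$ possibilities for $L_{\ba}$ by \eqref{std}. As $\ba$ is not rich, Lemma~\ref{siegel}(i) shows that $\#\Gamma(L_{\ba})\ll X^{1/2}$. All $n$ coordinates of $\ba$ lie in this set. So the number of points $\ba$ in question is
$$
\ll\ X^{8r^2+0.44n}\cdot X^2\cdot X^{n/2}\ \le\ X^{n+1}\ ,
$$
because $8r^2+1\le0.06\,n$ by \eqref{range}. This completes the proof of Theorem~\ref{t4}. \hfill$\Box$

\section{Where the law breaks down}

\subsection{Approximation by complete intersections}

The lower bounds come from intersecting hypersurfaces that pass close to $\x$. This is the familiar construction behind the approximation conjectures of \cite{Phi}. For almost all $\x$ it is easy to carry out.

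\begin{lemma}\label{ci}
Let $j,D\ge1$ be integers and let $0<\tau\le D/(j\cdot j!)$. For almost every $\x\in\I^j$ there are infinitely many algebraic $\ba\in\R^j$ of degree at most $D^j$ with $|\x-\ba|<H(\ba)^{-\tau}$.
\end{lemma}

\begin{proof}
Here constants may depend on $j$, $D$, $\x$ and $\ve$. Consider the space of real polynomials in $j$ variables of degree at most $D$. Its dimension is $N:=\binom{D+j}j>\tau jD^{j-1}$. Write $|P|$ for the largest modulus of a coefficient of $P$, and fix $\ve>0$ with
\begin{equation}\label{eps}
\tau(1+2\ve)\,jD^{j-1}\ <\ N\ .
\end{equation}
The non-constant monomials of degree at most $D$ define a non-degenerate map. So, by the theorem of Kleinbock and Margulis \cite[Theorem~A]{KM}, almost every $\x$ satisfies $|P(\x)|\gg|P|^{-(N-1)-\ve}$ for all non-zero integer polynomials $P$ in our space. Fix such an $\x$ which is not algebraic.

For large $T$ consider the norm $\|P\|:=\max(T^{-1}|P|,\,T^{N-1}|P(\x)|)$. Its unit ball has volume comparable to $1$. By the choice of $\x$, its first minimum on the lattice of integer polynomials is $\gg T^{-\ve/N}$. By Minkowski's second theorem the last minimum is $\ll T^{\ve(N-1)/N}$. So for large $T$, every real polynomial in our space is within distance $T^\ve$ of an integer polynomial. Choose integer polynomials $P_1,\dots,P_j$ with
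$$
\|P_i-T^{1+2\ve}(z_i-x_i)\|\ \le\ T^\ve\ .
$$
Then $T^{-1-2\ve}(P_1,\dots,P_j)(\mathbf z)=\mathbf z-\x+G(\mathbf z)$, where the polynomial map $G$ has coefficients of modulus at most $T^{-\ve}$ and $|G(\x)|\le T^{-N-\ve}$. For large $T$, the map $\mathbf z\mapsto\x-G(\mathbf z)$ is a contraction of the closed ball $B(\x,T^{-N})$. Its fixed point $\ba$ is a common zero of $P_1,\dots,P_j$ at which their Jacobian is non-zero.

Thus $\ba$ is algebraic, and all its conjugates are isolated common zeros of the $P_i$. By B\'ezout's theorem its degree is at most $D^j$. The arithmetic B\'ezout inequality \cite[Corollary~2.11]{KPS} bounds the sum of the absolute logarithmic heights of the isolated common zeros by $jD^{j-1}\log\max_i|P_i|+O(1)$. Hence $H(\ba)\ll T^{(1+2\ve)jD^{j-1}}$, and \eqref{eps} gives $|\x-\ba|\le T^{-N}<H(\ba)^{-\tau}$ for large $T$. Since $\ba\ne\x$, letting $T\to\infty$ produces infinitely many such points.
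\end{proof}

Appending zero coordinates changes neither degree nor height. Under the assumptions below, $W_d(\tau)$ therefore contains almost all of $\I^j\times\{\mathbf0\}$, and so
\begin{equation}\label{lower}
\cH^j(W_d(\tau))>0\qquad\text{whenever}\quad1\le j\le n\quad\text{and}\quad0<\tau\le\frac{\lfloor d^{1/j}\rfloor}{j\cdot j!}\ .
\end{equation}

\subsection{Proof of Theorem \ref{t3}(b) and Corollary \ref{c3}}

Theorem~\ref{t3}(b) is the case $\tau=(n+2)/j$ of \eqref{lower}.

For the corollary put $j:=\lfloor A/B\rfloor$, so that $jB<A<(j+1)B$. Let $n$ be large. Then \eqref{range} holds, $j\le r$ and $\tau\ge1+1/n$. The cover \eqref{cov} with $\rho=\psi(2^t)=2^{-t\tau}$ gives
$$
\dim W_d(\tau)\ \le\ \max\Big\{\frac{n+1}\tau\,,\ j+\frac{b_j}\tau\Big\}\ .
$$
By \eqref{bsize} and the inequality $A/(j+1)<B$, we have $b_j/\tau\to0$.

In the other direction, $W_d(\tau)$ contains $W_1(\tau)$, which has dimension $(n+1)/\tau$ by Jarn\'{\i}k's theorem \cite{Jar}. If $j\ge1$ then $A/j>B$, so \eqref{lower} applies for large $n$ and gives $\dim W_d(\tau)\ge j$. \hfill$\Box$

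\section{Appendix: Proof of Lemma \ref{growth}}

Some $i$ of the coordinates, say $z_1,\dots,z_i$, are algebraically independent in $\Q[Y]$. This gives the first inequality. For the second we pass from products of spaces to sums of sets by taking leading terms, as in the theory of Newton--Okounkov bodies \cite{KK}.

\subsection{Two sumset estimates}

Let $\Sigma\subset\Z^i$ consist of the origin and the $i$ unit vectors. Let $A$ and $B$ be finite sets with $\emptyset\ne A\subset B\subset\Z^i$ and $\Sigma\subset B$. We claim that
\begin{equation}\label{sums}
\#(A+B)\ \ge\ \frac{i+1}2\,\#A\qquad\text{and}\qquad\#(A+\underbrace{B+\dots+B}_{t-1})\ \ge\ \frac t2\,\#A\ .
\end{equation}
Adding $B$ to a non-empty finite subset of $\Z^i$ increases its size by at least $\#B-1\ge\frac12\#A$. This proves the second estimate.

For the first, we use Ruzsa's inequality \cite{Ruz}. It states that if $\#A\le\#B$ and $A+B$ is not contained in an affine hyperplane, then
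$$
\#(A+B)\ \ge\ \#B+i\,\#A-\frac{i(i+1)}2\ .
$$
This gives the claim when $\#A\ge i$. If $\#A<i$, note that two distinct translates of $\Sigma$ share at most one point. So $\#(A+\Sigma)\ge(i+1)\#A-\binom{\#A}2\ge\frac{i+1}2\#A$.

\subsection{Leading terms}

The projection $Y\to\C^i$ given by $z_1,\dots,z_i$ is \'etale on a dense Zariski open subset of $Y$. The image of this subset is Zariski open, so it contains a rational point $(c_1,\dots,c_i)$. Expand functions at a point of the subset above it, in the local coordinates $u_l:=z_l-c_l$. This defines a homomorphism $\Q[Y]\to\C[[u_1,\dots,u_i]]$. It is injective, because $\Q[Y]$ is a finitely generated domain of transcendence degree $i$ and the image contains $\Q[u_1,\dots,u_i]$.

Order $\Z_{\ge0}^i$ by total degree and then lexicographically. Let $S\subset\Q[Y]$ be a finite dimensional $\Q$--subspace. For $\mathbf a\in\Z_{\ge0}^i$, let $S[\mathbf a]\subset\C$ be the set of coefficients of $u^{\mathbf a}$ in those elements of $S$ which have no term with a smaller exponent. The $\Q$--spaces $S[\mathbf a]$ are the successive quotients of a filtration of $S$. So, with $A_l(S):=\{\mathbf a:\dim_\Q S[\mathbf a]\ge l\}$, we have
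\begin{equation}\label{layer}
\dim S\ =\ \sum_{\mathbf a}\dim_\Q S[\mathbf a]\ =\ \sum_{l\ge1}\#A_l(S)\ .
\end{equation}
Write $SS'$ for the span of the products of elements of two such spaces. Then $(SS')[\mathbf a+\mathbf a']$ contains $c\,S[\mathbf a]$ for every $c\in S'[\mathbf a']$. Hence
\begin{equation}\label{incl}
A_l(SS')\ \supset\ A_l(S)+A_1(S')\ .
\end{equation}

Now let $S$ be the image of the polynomials of degree at most $D$, so that $\dim S^t=\chi_Y(tD)$. It contains $1,u_1,\dots,u_i$, and so $\Sigma\subset A_1(S)$. Apply \eqref{sums} with $B=A_1(S)$ to each non-empty set $A=A_l(S)$, and sum over $l$. By \eqref{layer} and \eqref{incl}, for all $D,t\ge1$,
$$
\chi_Y(2D)\ \ge\ \frac{i+1}2\,\chi_Y(D)\qquad\text{and}\qquad\chi_Y(tD)\ \ge\ \frac t2\,\chi_Y(D)\ .
$$
Using the first of these twice and the second once proves the lemma. \hfill$\Box$

\end{document}
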